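\documentclass[12pt]{amsart}
\usepackage{amssymb,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\reg}{\operatorname{reg}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Ec}{{\mathcal E}}
\newcommand{\Kc}{{\mathcal K}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\Mb}{{\mathbf M}}
\newcommand{\ZZ}{{\mathbb Z}}
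\newcommand{\bl}{{\bm\ell}}

\begin{document}

\title[Regularity of symmetric ideals]{Eventual linearity of the regularity of symmetric ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Castelnuovo--Mumford regularity, symmetric ideal, Specht polynomial, FI-module}

\begin{abstract}
Let $I_n\subset K[x_1,\ldots,x_n]$ be generated by the orbits of finitely many given forms under the symmetric group. Le, Nagel, Nguyen and R\"omer conjectured that the Castelnuovo--Mumford regularity of $I_n$ is a linear function of $n$ for large $n$ (Murai and Raicu settled the monomial case). We prove this for arbitrary forms in characteristic $0$. In characteristic $p$, we prove it up to a periodic term whose period is a power of $p$. Both results extend to all finitely generated graded FI-modules over these rings. Moreover, finitely many variables may be left fixed, as in the Li-Li type ideals of Ren and Yanagawa.
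\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a field, and $\fS_n$ the symmetric group of $[n]:=\{1,\ldots,n\}$. For an ordered set $C=\{c_1,\ldots,c_r\}$, we write
$$\Delta(C):=\prod_{i<j}(x_{c_i}-x_{c_j}).$$
If $C_1,\ldots,C_d$ are the columns of a Young tableau of shape $\lambda$, then $\Delta(C_1)\cdots\Delta(C_d)$ is a {\it Specht polynomial}, and these polynomials generate the {\it Specht ideal} $I_\lambda$. Haiman and Woo proved that $I_\lambda$ is radical and found a universal Gr\"obner basis for it (see \cite{MOY}). Building on work of Li and Li \cite{LL}, Ren and Yanagawa \cite{RY} introduced two variants with less symmetry. The ideal $I_{l,\lambda}$ comes from tableaux in which the letter $1$ appears in $l$ different columns, and $I_{l,m,\lambda}$ is generated by the least common multiples of the resulting polynomials with $\Delta([m])$.

When the first row of $\lambda$ grows, all these ideals form chains of the following kind. Fix $m\ge 0$, and set
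$$S_n:=K[z_1,\ldots,z_m,x_1,\ldots,x_n]$$
with the standard grading. A sequence of homogeneous ideals $I_n\subsetneq S_n$, not all zero, is a {\it symmetric chain} if, for every injection $\iota:[n]\to[n']$, the substitution $x_u\mapsto x_{\iota(u)}$ takes $I_n$ into $I_{n'}$. The variables $z_s$ are left fixed, and the principal case is $m=0$. If $I_n\not\subset(z_1,\ldots,z_m)$ for some $n$, which is automatic when $m=0$, we set
\begin{equation}\label{w}
w:=\max\{\,k\mid I_n\subset(z_1,\ldots,z_m,x_1^k,\ldots,x_n^k)\ \text{for all $n$}\,\}.
\end{equation}
This number can be read off from any set of generators.

Le, Nagel, Nguyen and R\"omer \cite{LNNR} bounded $\reg I_n$ above by a linear function of $n$, and conjectured that it {\it equals} a linear function for $n\gg0$ (\cite[Conjecture~1.1]{LNNR}). They confirmed this in several cases, including that of Artinian quotients. For monomial ideals, the answer is also known.

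\begin{theorem}[Murai \cite{Mu}, Raicu \cite{Ra}]
Let $m=0$. For a symmetric chain of monomial ideals, $\reg I_n-(w-1)n$ is constant for $n\gg0$.
\end{theorem}

The conjecture holds for chains stable under the general linear groups as well, by Sam and Snowden \cite{SS} in characteristic $0$ and by Ganapathy \cite{G} in characteristic $p$. See \cite{G} for an account of the problem, and \cite{NSY} for the structure of symmetric modules on which the variables act nilpotently. A general symmetric ideal has neither a multigrading nor an action of a general linear group, and its initial ideals give only upper bounds for the regularity.

In this paper, we treat arbitrary symmetric chains. We call a function of $n$ {\it stable} if, for $n\gg0$, it is constant (when $\chr K=0$) or periodic with period a power of $p$ (when $\chr K=p>0$).

\begin{theorem}\label{main1}
For every symmetric chain, there is an integer $a\ge0$ such that $\reg I_n-an$ is stable. If $I_n\not\subset(z_1,\ldots,z_m)$ for some $n$, then $a=w-1$. In particular, if $\chr K=0$ and $m=0$, there is an integer $c$ with
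$$\reg I_n=(w-1)n+c\qquad\text{for all $n\gg0$}.$$
\end{theorem}

The conjecture in \cite{LNNR} is also formulated for several rows of variables, and for chains preserved only by increasing maps. We make no claim about those cases.

Theorem~\ref{main1} is a special case of a result on modules (see Section~2 for the definition). For a partition $\mu$, set $\mu[n]:=(n-|\mu|,\mu_1,\mu_2,\ldots)$. Let $D^{\mu[n]}$ be the corresponding simple $K\fS_n$-module, where $\mu$ is $p$-regular if $\chr K=p>0$.

\begin{theorem}\label{main2}
Let $M$ be a finitely generated graded FI-module over $(S_n)_{n\ge0}$ with $M_n\ne0$ for $n\gg0$. There is an integer $a\ge0$ with the following properties.
\begin{itemize}
\item[(1)] $\reg M_n-an$ is stable.
\item[(2)] Fix $i,j\in\ZZ$. For $n\gg0$, the composition factors of the $\fS_n$-module $\Ext^i_{S_n}(K,M_n)_{an+j}$ are of the form $D^{\mu[n]}$ with $|\mu|$ bounded, and the multiplicity of each $D^{\mu[n]}$ is stable.
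\end{itemize}
In particular, if $\chr K=0$, each Betti number $\beta_{n-i,\,(a+1)n+j}(M_n)$ is a polynomial in $n$ for $n\gg0$.
\end{theorem}

Example~\ref{period} shows that the periodicity in this theorem does occur. Nagel and R\"omer \cite{NR} proved that syzygies stabilize in each fixed homological degree. Part (2) is a counterpart for the opposite end of the resolution, which moves with $n$.

The main difficulty is the constant term, since it depends on cancellation in complexes whose size is in general exponential in $n$. The proof has three steps.
\begin{itemize}
\item[(1)] Using Specht polynomials, we find the slope $a$ and reduce the problem to finitely many of the spaces $\Ext^i(K,M_n)_{an+j}$ (Sections~2 and~3).
\item[(2)] We show that these spaces can be computed with monomials in which all but boundedly many variables have exponent exactly $a$ (Section~4). This is the central step.
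\item[(3)] What remains is linear algebra on permutation modules, in which $n$ is only a parameter. We handle it with ideas of Deligne \cite{De} and Harman \cite{H} (Section~5).
\end{itemize}

\section{The case of finite level}
For a finite set $U$, let $S_U:=K[z_1,\ldots,z_m,\ x_u\ (u\in U)]$, and let $\fm$ denote its graded maximal ideal. A graded FI-module over these rings, or simply an {\it $S$-module}, is a collection $M$ of graded $S_U$-modules $M_U$ with functorial, semilinear, degree preserving maps $\iota_*:M_T\to M_U$ for all injections $\iota:T\to U$. We write $M_n:=M_{[n]}$. An element of $M_T$ has {\it width} $\#T$, and we use the same letter for its image in $M_U$ when $T\subset U$. A symmetric chain gives an $S$-module $S/I$.

Submodules of finitely generated $S$-modules are finitely generated, by \cite[Section~6]{NR} over the base ring $K[z_1,\ldots,z_m]$. The same holds for {\it FI-spaces}, that is, functors from finite sets and injections to $K$-vector spaces.

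\medskip

\noindent{\bf Convention.} Our theorems are not affected by field extensions. So we assume that $K$ is algebraically closed and contains an element $\gamma$ transcendental over the prime field.

\medskip

Let $X$ and $\Kc$ be bounded complexes of finitely generated graded $S_n$-modules, with $\Kc$ free. If $\Kc\otimes X$ has cohomology of finite length, then tensoring with the \v Cech complex gives a spectral sequence
\begin{equation}\label{ss}
E_1^{s,t}=\Kc^s\otimes H^t_\fm(X)\ \Longrightarrow\ H^{s+t}(\Kc\otimes X).
\end{equation}

Let $k\ge0$. We say that $v\in M_T$ has {\it level at most $k$} if
$$\Delta(C_1)\cdots\Delta(C_d)\,v=0\quad\text{in }M_{T\sqcup C_1\sqcup\cdots\sqcup C_d}$$
for some disjoint sets $C_1,\ldots,C_d$ of new indices, each of size $k+1$. These elements form a submodule, which increases with $k$. The {\it level} of $M$ is the least $k$ for which this submodule is $M$, and is $\infty$ if there is no such $k$. A finitely generated $M$ has level $0$ if and only if $M_n=0$ for $n\gg0$.

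The antisymmetrization in the next proof is the device by which Moustrou, Riener and Verdure found Specht polynomials in symmetric ideals.

\begin{lemma}[cf. \cite{MRV}]\label{alt}
Let $M$ be an $S$-module.
\begin{itemize}
\item[(1)] Suppose that $gv=0$ in $M_{T\sqcup V}$, where $v\in M_T$ and $g\in S_V$ is homogeneous. If a monomial $\prod_{u\in V}x_u^{a_u}$ with all $a_u\le k$ occurs in $g$, then $v$ has level at most $k$.
\item[(2)] Suppose that $M$ is finitely generated of level $k$, with $1\le k<\infty$. There are integers $e\ge1$ and $c$ such that $M_n/(z_1^e,\ldots,z_m^e,x_1^e,\ldots,x_n^e)M_n$ is nonzero in degree $(k-1)n+c$ for all $n\gg0$.
\end{itemize}
\end{lemma}

\begin{proof}
Given integers $a_u\ge0$ for $u\in V$, form disjoint sets $C_u=\{c_{u,0},\ldots,c_{u,a_u-1},u\}$ by adding new indices. On $M_{T\sqcup\bigsqcup_u C_u}$, we have commuting operators
$$A_u(y):=\sum_{\sigma\in\fS_{C_u}}\operatorname{sgn}(\sigma)\,\sigma_*\Bigl(y\prod_{0\le i<a_u}x_{c_{u,i}}^{\,i}\Bigr).$$
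If $y$ is fixed by $\fS_{C_u}$, then $A_u(x_u^by)$ is $0$ for $b<a_u$, and is $\pm\Delta(C_u)y$ for $b=a_u$.

(1) Since $g$ is homogeneous, each of its other monomials has exponent less than $a_u$ at some $x_u$. Applying $\prod_uA_u$ to $gv=0$, we get $\prod_u\Delta(C_u)\,v=0$. Now enlarge each $C_u$ to size $k+1$.

(2) Take finitely many homogeneous generators $v_s\in M_{T_s}$. One of them, say $v\in M_T$, does not have level at most $k-1$. Choose $e$ with
$$e>(k-1)(\#T_s+1)+\deg v-\deg v_s\quad\text{for all $s$}.$$
It suffices to show that $v\prod_{u\in V}x_u^{k-1}$ is never a linear combination of elements $g\,\iota_*v_s$ of the same degree, where $g$ is a monomial with some exponent at least $e$. Such a $g$ has degree $(k-1)\#V+\deg v-\deg v_s$. By the choice of $e$, it has exponent less than $k-1$ at some $x_u$ with $u\in V\setminus\iota(T_s)$. Take all $a_u=k-1$. Then $\prod_uA_u$ kills every $g\,\iota_*v_s$, while it sends $v\prod_u x_u^{k-1}$ to $\pm\prod_u\Delta(C_u)\,v\ne0$.
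\end{proof}

\begin{corollary}\label{level w}
If the number $w$ in \eqref{w} is defined, then $S/I$ has level $w$.
\end{corollary}

\begin{proof}
Some form in $I$ contains a monomial in the $x_u$ with all exponents at most $w$. So the level is at most $w$ by Lemma~\ref{alt}(1). A Specht polynomial whose columns have length $w$ has all exponents less than $w$, and hence is not in $I$.
\end{proof}

For $k,\nu\ge1$, let $\Cc(k,\nu)$ be the class of finitely generated $S$-modules $M$ of level at most $k$ such that each $M_U$ satisfies the following condition.
\begin{itemize}
\item[$(*)$] At each point of the support, the $x$-coordinates take at most $\nu$ distinct values.
\end{itemize}
This class is closed under submodules and quotients, and $(*)$ implies $\dim M_U\le m+\nu$. Every finitely generated $M$ of level at most $k$ lies in some $\Cc(k,\nu)$. In fact, if a generator $v\in M_T$ is killed by $\Delta(C_1)\cdots\Delta(C_d)$, then every $\iota_*v$ vanishes near a point with at least $\#T+d(k+1)$ distinct $x$-coordinates.

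For $C\subset T$, set $f_C(X):=\prod_{c\in C}(X-x_c)$. For a finitely generated graded $S_T$-module $N$, define an $S$-module $P(N,C)$ by
$$P(N,C)_U:=\bigoplus_{\iota:T\hookrightarrow U}N\otimes_{S_T}S_U\big/\bigl(f_{\iota(C)}(x_u)\mid u\in U\setminus\iota(T)\bigr).$$
Since $f_C$ is monic, each summand is, over $S_T$, a direct sum of shifted copies of $N$. They are indexed by the monomials in the $x_u$, $u\notin\iota(T)$, with exponents less than $\#C$. In particular, $N\mapsto P(N,C)$ is exact.

We call $P(N,C)$ {\it basic} if $\#C\le k$ and $N$ satisfies $(*)$. Basic modules lie in $\Cc(k,\nu)$. Indeed, if $\#C'=\#C+1$, we may replace the last row of the Vandermonde determinant $\Delta(C')$ by $(f_C(x_u))_{u\in C'}$, so $\Delta(C')$ kills the generators.

\begin{lemma}\label{induction}
For $i\in\ZZ$, let $\Pc_i(M)$ be a statement about $M\in\Cc(k,\nu)$. Assume the following.
\begin{itemize}
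\item[(a)] There is $i_0$ such that $\Pc_i(M)$ holds for all $M$ and all $i>i_0$.
\item[(b)] $\Pc_i(M)$ holds for all $i$ if $M$ is basic.
\item[(c)] For an exact sequence $0\to M'\to M\to M''\to0$ in $\Cc(k,\nu)$, the statements $\Pc_i(M')$ and $\Pc_i(M'')$ imply $\Pc_i(M)$, and the statements $\Pc_i(M)$ and $\Pc_{i+1}(M')$ imply $\Pc_i(M'')$.
\end{itemize}
Then $\Pc_i(M)$ holds for all $i$ and $M$.
\end{lemma}

\begin{proof}
First, we show that a nonzero $M\in\Cc(k,\nu)$ receives a nonzero map from a basic module. Multiply a nonzero homogeneous element successively by difference products on $k+1$ new indices, and stop just before it vanishes. We get $0\ne y\in M_{T'}$ which is killed by the difference product on any $k+1$ new indices. Let $C$ be a set of new indices, of the largest size at most $k$, such that $v:=\Delta(C)y$ is nonzero in $M_T$, where $T:=T'\sqcup C$. For a further new index $u$, we have
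$$f_C(x_u)\,v=\pm\Delta(C\sqcup\{u\})\,y=0.$$
Hence the inclusion $S_Tv\subset M_T$ induces a nonzero map $P(S_Tv,C)\to M$.

By noetherianity, every $M$ has a finite filtration whose factors are quotients of basic modules. If $\Pc_{i+1}$ holds for all modules, then $\Pc_i$ holds for these factors by (b) and (c), and hence for $M$. So the assertion follows from (a) by descending induction on $i$.
\end{proof}

\begin{proposition}\label{upper}
For $M\in\Cc(k,\nu)$, there is an integer $c$ such that $H^i_\fm(M_n)_j=0$ for all $i$, $n$ and $j>(k-1)n+c$.
\end{proposition}

\begin{proof}
Let $\Pc_i(M)$ be the existence of such a bound for $H^i_\fm$. Condition (a) holds with $i_0=m+\nu$, and (c) follows from the long exact sequence. Each summand of $P(N,C)_n$ is finite over $S_T$, so its local cohomology can be computed over $S_T$. There it is a sum of modules $N(-s)$ with $0\le s\le(k-1)n$. This gives (b).
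\end{proof}

\section{A reduction of the general case}
An $S$-module $G$ is {\it induced} (from width $e$) if the natural map
$$\bigoplus_{T\subset U,\ \#T=e}G_T\otimes_{S_T}S_U\longrightarrow G_U$$
is bijective for all $U$. By flatness, a submodule of $G$ generated by elements of width $e$ is again induced. A module is {\it semi-induced} if it has a finite filtration with induced factors. The next result is modeled on a theorem of Nagpal \cite{N} for constant coefficients (see also \cite{SS}).

\begin{proposition}\label{complex}
For a finitely generated $S$-module $M$, there is a bounded complex
$$G^\bullet:\quad 0\longrightarrow M=G^0\longrightarrow G^1\longrightarrow G^2\longrightarrow\cdots$$
of finitely generated $S$-modules such that $G^i$ is semi-induced for $i\ge1$, and all cohomology modules have finite level.
\end{proposition}

\begin{proof}
Suppose that $M$ is generated in width at most $d$. By induction on $d$, it suffices to find a map from $M$ to a finitely generated semi-induced module whose kernel has finite level and whose cokernel is generated in width at most $d-1$.

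Let $\Omega$ be an infinite set of new indices, and $\Sigma$ the set of nonzero forms in $K[x_\omega\mid\omega\in\Omega]$. Set
$$\Mb_U:=\Sigma^{-1}\varinjlim_{W}M_{U\sqcup W},$$
where $W$ runs over the finite subsets of $\Omega$. Then $\Mb$ is an $S$-module generated in width at most $d$, though not finitely. The kernel of $M\to\Mb$ has finite level by Lemma~\ref{alt}(1) and noetherianity. Let $\Mb^e$ be the submodule generated by the elements of width at most $e$, so that $\Mb^{-1}=0$ and $\Mb^d=\Mb$.

\medskip

\noindent{\bf Claim.} $\Mb^e/\Mb^{e-1}$ is induced from width $e$.

\medskip

\noindent{\it Proof of Claim.} Only injectivity is in question. For a set $T$ of size $e$, put
$$M'_V:=M_{T\sqcup V}\Big/\sum_{t\in T}S_{T\sqcup V}\,M_{(T\setminus\{t\})\sqcup V}.$$
This is functorial in $V$, and we define $\Mb'$ from $M'$ as above. Note that $\Mb'_\emptyset=\Mb_T/\Mb^{e-1}_T$. For $U\supset T$, the projection $\Mb_U\to\Mb'_{U\setminus T}$ kills $\Mb^{e-1}_U$, and it kills $S_U\Mb_{T'}$ for every other subset $T'$ of size $e$. So it suffices to show that $\Mb'_\emptyset[x_u\mid u\in V]\to\Mb'_V$ is injective. Adding one variable at a time, we need only treat the map $\Mb'_V[x_u]\to\Mb'_{V\sqcup\{u\}}$.

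Suppose that $\sum_{s=0}^rx_u^sv_s=0$. After clearing denominators, we may assume that $v_s\in M'_{V\sqcup W}$ and that the relation holds in $M'_{V\sqcup\{u\}\sqcup W}$. Choose $C\subset\Omega\setminus W$ of size $r+1$, and send $u$ to each element of $C$ in turn. Cramer's rule gives $\Delta(C)v_s=0$ for all $s$. Since $\Delta(C)\in\Sigma$, all $v_s$ vanish in $\Mb'_V$. \qed

\medskip

Next we show, by induction on $e$, that each finitely generated $L\subset\Mb^e$ lies in a semi-induced submodule $G\subset\Mb^e$ generated by finitely many elements of width at most $e$. Enlarging $L$ if necessary, we may assume that it is generated in width at most $e$. Its image in $\Mb^e/\Mb^{e-1}$ is induced by the Claim. The finitely generated module $L\cap\Mb^{e-1}$ lies in some $G'\subset\Mb^{e-1}$ given by the induction hypothesis, and $G:=L+G'$ has the required properties.

Finally, take $e=d$, and let $L$ be the image of $M$. No enlargement is needed, so $G/L$ is a quotient of $G'$ and is generated in width at most $d-1$.
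\end{proof}

From now on, we fix a finitely generated $M$ with $M_n\ne0$ for $n\gg0$, and a complex $G^\bullet$ as above. If $M$ has finite level, we take $G^i=0$ for $i\ge1$. Let $\kappa$ be the largest level of a cohomology module of $G^\bullet$, and set
$$k:=\max\{\kappa,1\},\qquad \Ec^{i,j}_n:=\Ext^i_{S_n}(K,M_n)_{(k-1)n+j}.$$

\begin{proposition}\label{window}
There are an integer $\rho$ and a finite set $J\subset\ZZ^2$ such that, for $n\gg0$,
$$\reg M_n=\max\bigl(\{\rho\}\cup\{(k-1)n+i+j\mid(i,j)\in J,\ \Ec^{i,j}_n\ne0\}\bigr).$$
If $k\ge2$, the second set is nonempty for $n\gg0$.
\end{proposition}

\begin{proof}
The components of a module induced from width $e$ have projective dimension at most $m+e$. Hence there is $i_0\ge0$ such that
\begin{equation}\label{tor}
\Tor_i^{S_n}(K,M_n)\cong\Tor_i^{S_n}(K,G_n^\bullet)\quad\text{for all $n$ and all $i>i_0$}.
\end{equation}
For fixed $i$, the spaces $\Tor_i^{S_n}(K,M_n)$ form a finitely generated graded FI-space, since $M$ has a resolution by finitely generated free $S$-modules (\cite{NR}). It lives in finitely many degrees, and each graded piece is eventually zero or eventually nonzero. So $\max\{j-i\mid i\le i_0,\ \beta_{i,j}(M_n)\ne0\}$ has a constant value $\rho$ for $n\gg0$. If $\kappa=0$, then $G^\bullet_n$ is exact for $n\gg0$, and we take $J=\emptyset$.

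Assume that $\kappa=k\ge1$. There is $i_1$ such that $H^i_\fm(G_n^\bullet)=0$ for all $n$ unless $0\le i\le i_1$. We first show that
$$r(n):=\max\{i+j\mid H^i_\fm(G^\bullet_n)_j\ne0\}$$
satisfies $|r(n)-(k-1)n|\le c$ for some $c$ and all $n\gg0$. The upper bound follows by applying Proposition~\ref{upper} to the cohomology of $G^\bullet$.

For the lower bound, let $q$ be the largest index such that $H:=H^q(G^\bullet)$ has level $k$, and let $X:=\tau_{\le q}G^\bullet$. Take $e$ for $H$ as in Lemma~\ref{alt}(2), and let $\Kc$ be the Koszul complex on the $e$-th powers of the variables, with $\Kc^{-s}$ generated in degree $es$. Then $H^q(\Kc\otimes X_n)$ is the quotient of $H_n$ considered in that lemma. In \eqref{ss}, only the terms $\Kc^{-s}\otimes H_\fm^{q+s}(X_n)$ with $s$ bounded contribute to it. So some $H^i_\fm(X_n)$ is nonzero in a degree at least $(k-1)n-c'$, with $c'$ independent of $n$. The cohomology of $G^\bullet/X$ has level at most $k-1$. Hence, for $n\gg0$, the local cohomology of $G_n^\bullet/X_n$ vanishes in these degrees (by Proposition~\ref{upper} if $k\ge2$, and trivially if $k=1$). The lower bound follows.

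Now apply \eqref{ss} to $G^\bullet_n$ and the Koszul cochain complex on the variables. The term $E_1^{s,t}$ is a sum of copies of $H^t_\fm(G^\bullet_n)(s)$, and $s\ge0$. Hence $\Ext^i(K,G_n^\bullet)_j=0$ if $i+j>r(n)$. If $i+j=r(n)$, no nonzero differential enters or leaves $(E^{0,i})_j$. So $\Ext^i(K,G^\bullet_n)_{r(n)-i}\ne0$ for some $0\le i\le i_1$.

Recall that $\Ext^i(K,-)_j\cong\Tor_{m+n-i}(K,-)_{m+n+j}$. For $n\gg0$, we have $m+n-i_1>i_0$. Thus \eqref{tor} shows that $r(n)=\max\{j-i\mid i>i_0,\ \beta_{i,j}(M_n)\ne0\}$, and that we can take $J=\{(i,j)\mid 0\le i\le i_1,\ |i+j|\le c\}$.
\end{proof}

\section{Near the corner of the Betti table}
We keep the integer $k$. For a finitely generated $S$-module $L$ and $j\in\ZZ$, set $L^{(j)}_U:=(L_U)_{(k-1)\#U+j}$. This is an FI-space under the twisted maps
$$\iota_\sharp(v):=\iota_*(v)\prod_{u\in U\setminus\iota(T)}x_u^{k-1}\qquad(\iota:T\hookrightarrow U).$$
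It need not be finitely generated. However, the FI-subspace $F_bL^{(j)}$ generated by the elements of width at most $b$ is finitely generated.

Let $\Kos^i(L)_U$ be the tensor product of $L_U$ with the $i$-th exterior power of the $K$-vector space with basis $dz_1,\ldots,dz_m$, $dx_u$ $(u\in U)$, where these symbols have degree $-1$. Each $\Kos^i(L)$ is a finitely generated $S$-module, and it belongs to $\Cc(k,\nu)$ if $L$ does. Multiplication by $\sum_sz_s\,dz_s+\sum_ux_u\,dx_u$ is a differential $\partial$, whose cohomology is $\Ext_{S_U}^\bullet(K,L_U)$. It does not commute with $\iota_\sharp$, but we have
\begin{equation}\label{diff}
\partial(\iota_\sharp y)=\iota_\sharp(\partial y)+\sum_{u\in U\setminus\iota(T)}\iota^u_\sharp\,(x_*^k\,dx_*\wedge y),
\end{equation}
where $\iota^u:T\sqcup\{*\}\to U$ extends $\iota$ by $*\mapsto u$. In particular, $\partial$ takes $F_b$ into $F_{b+1}$.

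\begin{theorem}\label{bounded}
Fix $i$ and $j$. There are integers $b\le b'$ such that the following hold for every $n$.
\begin{itemize}
\item[(1)] Each class in $\Ec_n^{i,j}$ is represented by a cocycle in $F_b\Kos^i(M)_n^{(j)}$.
\item[(2)] Each coboundary in $F_b\Kos^i(M)_n^{(j)}$ is the image of an element of $F_{b'}\Kos^{i-1}(M)_n^{(j)}$.
\end{itemize}
\end{theorem}

To prove this, we treat all $n$ at once. Define graded vector spaces by
$$\Pi(L)_j:=\prod_{n\ge0}L_n^{(j)},\qquad\Theta(L)_j:=\bigcup_{b\ge0}\,\prod_{n\ge0}F_bL_n^{(j)},\qquad Q(L):=\Pi(L)/\Theta(L).$$
Since $F_bL_n^{(j)}=L_n^{(j)}$ for $n\le b$, a sequence with finitely many nonzero terms lies in $\Theta(L)$.

\begin{lemma}\label{exact}
The functors $\Pi$, $\Theta$ and $Q$ are exact on finitely generated $S$-modules.
\end{lemma}

\begin{proof}
This is clear for $\Pi$, and $\Theta$ preserves injections and surjections. If $L'\subset L$, the FI-space $L'^{(j)}\cap F_bL^{(j)}$ is finitely generated, so it lies in $F_{b'}L'^{(j)}$ for some $b'$. Hence $\Theta$ is exact, and then so is $Q$.
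\end{proof}

The length of $\Kos^\bullet(L)_n$ grows with $n$, so Lemma~\ref{induction} does not apply to it directly. We first use a Koszul complex of fixed length. Fix $\nu$, and set
$$\ell_s:=\sum_{u=1}^n\gamma^ux_u^s,\qquad\bl:=(z_1,\ldots,z_m,\ell_1,\ldots,\ell_{k^2\nu}).$$
The weights are chosen so that no nonempty sum of distinct $\gamma^u$ is zero. Multiplication by $\ell_s$ takes $F_bL_n^{(j)}$ into $F_{b+1}L_n^{(j+s)}$. Thus the members of $\bl$ act as commuting operators on $\Pi(L)$, $\Theta(L)$ and $Q(L)$, naturally in $L$.

\begin{proposition}\label{key}
For $L\in\Cc(k,\nu)$, the Koszul homology $H_\bullet(\bl;Q(L))$ is zero.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{induction} to the statements $H_{-i}(\bl;Q(L))=0$. Condition (a) is clear, and (c) follows from Lemma~\ref{exact}. So let $P=P(N,C)$ be basic, with $C\subset T$, and write $h(N):=H_\bullet(\bl;Q(P))$. We prove $h(N)=0$ by induction on $\dim N$. Using a prime filtration, we may assume that $N=S_T/\mathfrak q$ for a homogeneous prime $\mathfrak q$.

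Suppose that $N=K$. The summand of $P_n$ indexed by $\iota$ is spanned by monomials in the $x_u$, $u\notin\iota(T)$, with exponents at most $k-1$. In degree $(k-1)n+j$, at most $|j|$ of these exponents are less than $k-1$. So $F_{\#T+|j|}P^{(j)}=P^{(j)}$ and $Q(P)=0$.

Suppose that $N\ne K$. The domain $N$ acts on $P$ by endomorphisms, and hence on $\Pi(P)$, $\Theta(P)$ and $Q(P)$. For each nonzero homogeneous $\delta\in N$ of positive degree, we have $h(N/\delta N)=0$ by induction, so $\delta$ acts bijectively on $h(N)$. It suffices to find one such $\delta$ which acts locally nilpotently. If some $z_s$ is nonzero in $N$, we take $\delta=z_s$, which kills $h(N)$. Otherwise, let $v_1,\ldots,v_r$ be the distinct nonzero elements among the images of the $x_t$ $(t\in T)$ in $N$. We have $1\le r\le\nu$ by $(*)$. Set $\delta:=v_1\cdots v_r$. By the long exact sequence, it is enough to prove the following two claims.

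\medskip

\noindent{\bf Claim 1.} $\delta$ is locally nilpotent on $H_\bullet(\bl;\Pi(P))$.

\medskip

\noindent{\it Proof of Claim 1.} Take a point in the support of $P_n$, and let $\xi_1,\ldots,\xi_{r'}$ be its distinct nonzero $x$-coordinates, so that $r'\le\nu$. At this point, $\ell_s=\sum_tc_t\xi_t^s$ with all $c_t\ne0$. If $r'\ge1$, the Vandermonde determinant shows that $\ell_1,\ldots,\ell_{r'}$ do not all vanish. Hence $H_\bullet(\bl;P_n)$ has finite length. By \eqref{ss} and Proposition~\ref{upper}, it vanishes in degrees above $(k-1)n+c$, with $c$ independent of $n$. So $H_\bullet(\bl;\Pi(P))$ vanishes in degrees above $c$, while $\delta$ has positive degree. \qed

\medskip

\noindent{\bf Claim 2.} $H_\bullet(\bl;\Theta(P))[\delta^{-1}]=0$.

\medskip

\noindent{\it Proof of Claim 2.} Consider the polynomial
$$\pi(X):=1-\prod_{t=1}^r\bigl(1-X^k/v_t^k\bigr)^k=\sum_{s=1}^{k^2\nu}\pi_sX^s\ \in N[\delta^{-1}][X].$$
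Over $N$, write $f_C=X^eg$, where $g$ is a product of factors $X-v_t$ and $e+\deg g\le k$. Then $X^e$ divides $\pi$, and $g$ divides $1-\pi$. So $\pi$ is idempotent modulo $f_C$. If $e\le k-1$, then $f_C$ divides $(1-\pi)X^{k-1}$. If $e=k$, then $f_C$ divides $\pi$. In either case,
\begin{equation}\label{eigen}
\pi(X)\,X^{k-1}\equiv\varepsilon X^{k-1}\pmod{f_C}\qquad\text{for some }\varepsilon\in\{0,1\}.
\end{equation}
The operator
$$\Phi:=\sum_s\pi_s\ell_s=\sum_{u=1}^n\gamma^u\pi(x_u)$$
on $\Theta(P)[\delta^{-1}]$ induces zero on Koszul homology. So it suffices to show that $\Phi$ is bijective.

Fix $\iota:T\hookrightarrow[n]$ and $B\subset[n]\setminus\iota(T)$. In the summand of $P_n[\delta^{-1}]$ indexed by $\iota$, consider the elements
$$y\prod_{u\notin\iota(T)\cup B}x_u^{k-1},\qquad y\in N[\delta^{-1}][x_u\mid u\in B].$$
For $t\in T$, the operator $\pi(x_{\iota(t)})$ is $1$ if $x_t\ne0$ in $N$, and is $0$ otherwise. Together with \eqref{eigen}, this shows that $\Phi$ acts on these elements as $\alpha+\sum_{u\in B}\gamma^u\pi(x_u)$, where $\alpha$ is the sum of the $\gamma^u$ over a nonempty set disjoint from $B$. Since the $\pi(x_u)$ are commuting idempotents, this action has the inverse
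$$\sum_{B'\subset B}\Bigl(\alpha+\sum_{u\in B'}\gamma^u\Bigr)^{-1}\prod_{u\in B'}\pi(x_u)\prod_{u\in B\setminus B'}\bigl(1-\pi(x_u)\bigr).$$
The inverse is a polynomial in the $x_u$ with $u\in B$, and $\delta^{k^2\#B}$ clears its denominators. It follows that, for every $n$ and every $y\in F_bP_n^{(j)}$, we have $\delta^{k^2b}y=\Phi(y')$ for some $y'\in F_bP_n^{(j+k^2br)}$. Thus $\Phi$ is surjective on $\Theta(P)[\delta^{-1}]$. Taking $B=[n]\setminus\iota(T)$, we see that $\Phi$ is injective on each $P_n[\delta^{-1}]$. As $P_n$ is free over $N$, it is injective on $\Theta(P)[\delta^{-1}]$ too. This proves Claim 2, and hence the proposition.
\end{proof}

\noindent{\it The proof of Theorem~\ref{bounded}.} Call a finitely generated $L$ {\it good} if the complex $Q(\Kos^\bullet(L))$ is exact. By Lemma~\ref{exact}, if two terms of a short exact sequence are good, so is the third.

First, let $L\in\Cc(k,\nu)$ and $X:=Q(\Kos^\bullet(L))$. Let $\Kc$ be the Koszul complex on $\bl$. Each $\Kc\otimes X^i$ is exact by Proposition~\ref{key}, and $\Kc$ is bounded, so $\Kc\otimes X$ is exact. On the other hand, multiplication by $\ell_s$ on $\Kos^\bullet(L)_n$ is null-homotopic, through the contraction sending $dx_u$ to $\gamma^ux_u^{s-1}$. The same holds for $z_s$, through the contraction sending $dz_s$ to $1$. These homotopies preserve $F_b$ and commute with $\bl$, so they act on $X$. Hence $\Kc\otimes X$ is isomorphic to a direct sum of shifts of $X$, and $L$ is good.

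Next, let $L$ be induced from width $e$. Then $\Kos^\bullet(L)_n$ is the direct sum, over the subsets $T\subset[n]$ of size $e$, of the tensor product of $\Kos^\bullet(L)_T$ and the Koszul cochain complex of $K[x_u\mid u\notin T]$. In particular, its $i$-th cohomology vanishes for $n>e+i$. Give $x_u$ and $dx_u$ the degrees $1$ and $-1$ in the $u$-th coordinate. The complex then splits into components indexed by the pairs $(T,\bm a)$ with $\bm a\in\ZZ^{[n]\setminus T}$. We call $\#\{u\mid a_u\ne k-1\}$ the {\it defect} of the component.

An element of $F_b$ has only components of defect at most $b$. Conversely, in cohomological degree $i$, these components lie in $F_{b+e+i}$. So a homogeneous sequence belongs to $\Theta(\Kos^i(L))$ if and only if the defects of its nonzero components are bounded. Suppose that $y\in\Pi(\Kos^i(L))_j$ and that $\partial y$ has defects at most $b$. Subtracting from $y$ its components of defect at most $b$, we get a cocycle. This is a coboundary up to finitely many terms. Hence $L$ is good.

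Thus the cohomology modules of $G^\bullet$ and the terms $G^i$ with $i\ge1$ are good, and therefore so is $M$. In other words,
\begin{equation}\label{qis}
\Theta(\Kos^\bullet(M))\longrightarrow\Pi(\Kos^\bullet(M))
\end{equation}
is an isomorphism on cohomology.

Suppose that (1) fails for every $b$. A failure for $b$ can occur only at $n>b$. So there are $n_1<n_2<\cdots$ and cocycles $y_t\in\Kos^i(M)^{(j)}_{n_t}$ such that $y_t$ is not cohomologous to an element of $F_t$. With zeros in the other places, they form a cocycle contradicting the surjectivity of \eqref{qis} on cohomology. Now fix $b$ as in (1). If (2) failed for every $b'$, the same construction with coboundaries in $F_b$ would contradict the injectivity. \qed

\section{Under the change of $n$}
Let $R^d$ be the FI-space such that $R^d_U$ has the injections $[d]\to U$ as a basis. A finite direct sum of these is called {\it free}. The {\it pattern} of two injections $\iota,\iota'$ into $[n]$ is the set $\{(s,s')\mid\iota(s)=\iota'(s')\}$. A family of linear maps $R^d_n\to R^{d'}_n$ is {\it polynomial} if the matrix entry at $(\iota,\iota')$ is the value at $n$ of a polynomial over $K$ depending only on the pattern. We extend this notion blockwise to free FI-spaces.

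Morphisms of free FI-spaces are polynomial, and so is the map $R^d_n\to R^{d+1}_n$ given by $\iota\mapsto\sum_u\iota^u$. Composites of polynomial families are polynomial. Indeed, the number of injections having prescribed patterns with $\iota$ and $\iota'$ is zero or a falling factorial in $n-\#(\operatorname{im}\iota\cup\operatorname{im}\iota')$.

The next lemma is a form of Deligne's interpolation in characteristic $0$, and of Harman's periodicity in characteristic $p$. We prove the version that we need.

\begin{lemma}[cf. \cite{De,H}]\label{interpolation}
Let $Z^0\xleftarrow{\ \beta\ }Z^1\xrightarrow{\ \varphi\ }Z^2\xleftarrow{\ \alpha\ }Z^3$ be polynomial families between free FI-spaces generated in width at most $d$. Let $H_n$ be the image of $\ker\beta_n$ in $\operatorname{coker}\alpha_n$ under $\varphi_n$. For $n>2d$, the composition factors of $H_n$ are of the form $D^{\mu[n]}$ with $|\mu|\le d$, and their multiplicities are stable.
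\end{lemma}

\begin{proof}
Throughout the proof, $n>2d$, and $\mu,\eta$ are partitions of size at most $d$. The dominance order among the $\mu[n]$ does not depend on $n$. Let $\fS_{\mu[n]}$ denote the Young subgroup. Note that $R^e_n=K[\fS_n/\fS_{\mu[n]}]$ for $\mu=(1^e)$.

Assume that $\chr K=0$. By Young's rule, only the $D^{\eta[n]}$ occur in $H_n$, and
$$\dim H_n^{\fS_{\mu[n]}}=\sum_\eta K_{\eta[n],\mu[n]}\,[H_n:D^{\eta[n]}].$$
The matrix of these Kostka numbers is unitriangular and independent of $n$. So it suffices to show that the left side is eventually constant. The space $(R^e_n)^{\fS_{n-|\mu|}}=\Hom_{\fS_n}(R_n^{|\mu|},R^e_n)$ has a basis indexed by patterns, and $\fS_\mu$ permutes this basis independently of $n$. Hence, on taking $\fS_{\mu[n]}$-invariants, $\alpha,\beta,\varphi$ become matrices of fixed size whose entries are polynomials in $n$. Taking invariants is exact, so in terms of these matrices the dimension in question is
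$$\rk\begin{pmatrix}\beta&0\\ \varphi&\alpha\end{pmatrix}-\rk\beta-\rk\alpha.$$
This is constant for $n\gg0$.

Assume that $\chr K=p>0$, and let $q>d$ be a positive power of $p$. Set
$$E_n:=\End_{\fS_n}\Bigl(\bigoplus_\mu K[\fS_n/\fS_{\mu[n]}]\Bigr).$$
The orbits on pairs of tabloids give a basis of $E_n$, indexed independently of $n$. A structure constant counts the tabloids in prescribed positions relative to two given ones. So it has the form $\sum_{r\le d}c_r\binom{n-s}{r}$, where $s$ is the number of letters below the first row in at least one of the given tabloids, and the integers $c_r$ do not depend on $n$. By Lucas' theorem, the algebra $E_n$ with this basis depends only on $n$ modulo $q$. The same is true of $\alpha_n,\beta_n,\varphi_n$, viewed as matrices over $E_n$.

Let $\mathcal R_n$ be the category of finite dimensional polynomial $GL_n(K)$-modules whose composition factors are among the simple modules $L_\mu$ of highest weight $\mu[n]^\perp$, where $\perp$ denotes the conjugate partition. These weights form a lower filter for the dominance order, so $\mathcal R_n$ is a highest weight category. We use the following standard facts.
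\begin{itemize}
\item[(i)] The module $\Lambda_\mu:=\bigotimes_s\bigwedge^{\mu[n]_s}K^n$ is tilting. It has the indecomposable tilting module labeled by $\mu$ as a summand exactly once, and its other summands have labels $\eta$ with $\eta[n]\rhd\mu[n]$ (\cite[\S3]{Do1}).
\item[(ii)] Taking the $(1^n)$-weight space and tensoring with the sign is an exact functor to $\fS_n$-modules. It sends $\Lambda_\mu$ to $K[\fS_n/\fS_{\mu[n]}]$. It sends $L_\mu$ to $D^{\mu[n]}$ if $\mu$ is $p$-regular, and to $0$ otherwise (\cite[Chapter~6]{Gr}, \cite[\S3]{Do1}).
\item[(iii)] (Ringel duality.) For $\Lambda:=\bigoplus_\mu\Lambda_\mu$, the algebra $\End(\Lambda)$ is quasi-hereditary for the reversed order. The functor $\Psi:=\Hom(\Lambda,-)$ is fully faithful on modules with a good filtration. It takes the injective hull $I_\mu$ of $L_\mu$ in $\mathcal R_n$ to the indecomposable tilting $\End(\Lambda)$-module labeled by $\mu$ (\cite{Ri}, \cite[Appendix]{Do2}).
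\end{itemize}
The functor in (ii) identifies $\End(\Lambda)$ with $E_n$. In fact, it is injective on $\Hom(\Lambda_\mu,\Lambda_\eta)$, since $\Lambda_\mu$ is a quotient of $(K^n)^{\otimes n}$ and so is generated by its $(1^n)$-weight space. The dimensions agree, since $\langle e_{\mu[n]},e_{\eta[n]}\rangle=\langle h_{\mu[n]},h_{\eta[n]}\rangle$ for the Hall inner product.

Hence our diagram lifts to a diagram of tilting modules $\widetilde Z^s$ in $\mathcal R_n$. Define $\widetilde H_n$ from it in the same way as $H_n$. By (ii), only the $D^{\mu[n]}$ occur in $H_n$, and
$$[H_n:D^{\mu[n]}]=[\widetilde H_n:L_\mu]=\dim\Hom(\widetilde H_n,I_\mu).$$
Since $\Hom(-,I_\mu)$ is exact, this number is determined by the diagram of vector spaces $\Hom(\widetilde Z^s,I_\mu)=\Hom_{E_n}(\Psi\widetilde Z^s,\Psi I_\mu)$. The diagram of projective modules $\Psi\widetilde Z^s$ depends only on $n$ modulo $q$. By (i), so does the labeling of the indecomposable projective $E_n$-modules. By (iii), so does $\Psi I_\mu$, and the assertion follows.
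\end{proof}

\noindent{\it The proof of Theorems~\ref{main1} and \ref{main2}.} Set $a:=k-1$. Fix $i,j$, take $b\le b'$ as in Theorem~\ref{bounded}, and consider the finitely generated FI-spaces
\begin{align*}
Y^0&:=F_{b+1}\Kos^{i+1}(M)^{(j)},&Y^1&:=F_b\Kos^i(M)^{(j)},\\
Y^2&:=F_{b'+1}\Kos^i(M)^{(j)},&Y^3&:=F_{b'}\Kos^{i-1}(M)^{(j)}.
\end{align*}
That theorem identifies $\Ec_n^{i,j}$, as an $\fS_n$-module, with the image of $\ker(\partial:Y^1_n\to Y^0_n)$ in $Y^2_n/\partial Y^3_n$.

Choose presentations $B^s\to A^s\to Y^s\to0$ by free FI-spaces, with $A^1$ and $A^3$ generated in width at most $b$ and $b'$, respectively. The inclusion $Y^1\subset Y^2$ lifts to a morphism $A^1\to A^2$. For each chosen generator $y$ of $Y^1$ or $Y^3$, lift $\partial y$ and $x_*^k\,dx_*\wedge y$ to $A^0$ or $A^2$. Then the right side of \eqref{diff} defines polynomial families $A^1_n\to A^0_n$ and $A^3_n\to A^2_n$ lifting $\partial$. So $\Ec_n^{i,j}$ is the module $H_n$ of Lemma~\ref{interpolation} for the diagram
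$$A^0\longleftarrow A^1\oplus B^0\longrightarrow A^2\longleftarrow A^3\oplus B^2,$$
in which the middle map is zero on $B^0$. This proves Theorem~\ref{main2}(2). The statement on Betti numbers follows, since $\dim D^{\mu[n]}$ is a polynomial in $n$ in characteristic $0$.

In particular, whether $\Ec^{i,j}_n$ vanishes is a stable function of $n$. So Theorem~\ref{main2}(1) follows from Proposition~\ref{window}. For Theorem~\ref{main1}, take $M=S/I$ and use $\reg I_n=\reg M_n+1$ for $n\gg0$. When $w$ is defined, we have $k=w$ by Corollary~\ref{level w}. \qed

\medskip

Le, Nagel, Nguyen and R\"omer made a parallel conjecture for the projective dimension in \cite{LNNR2}. Our results give the following case of it in characteristic $0$.

\begin{corollary}
If a squarefree monomial in the $x_u$ occurs in some element of a symmetric chain, then $\operatorname{pd}(S_n/I_n)-n$ is stable.
\end{corollary}

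\begin{proof}
Here $w=1$, so $S_n/I_n$ has bounded dimension and bounded regularity. Its depth is the least $i$ with $\Ext^i(K,S_n/I_n)\ne0$, and this space lives in degrees between $-i$ and $\reg(S_n/I_n)-i$. So only finitely many $\Ec^{i,j}_n$ are involved. Now use Theorem~\ref{main2}(2) and the Auslander--Buchsbaum formula.
\end{proof}

\begin{example}
Fix $l$, $m$ and a partition $\mu$ with $r\ge1$ parts, and let $\lambda=\mu[n+l-1]$. The ideals $I_{l,m,\lambda}\subset K[x_1,\ldots,x_n]$ of \cite{RY}, which need not be radical, form a symmetric chain with the fixed variables $x_1,\ldots,x_m$. So their regularity is eventually linear in characteristic $0$. For $I_{l,\lambda}$, put $x_1=0$ in a generator. The result is nonzero, and the largest exponent in each of its monomials is $r$. Hence $w=r$, and $\reg I_{l,\lambda}-(r-1)n$ is stable.
\end{example}

\begin{example}\label{period}
The periodic term in Theorem~\ref{main2} cannot be removed. Let $\chr K=p>0$ and $m=0$. Set $N_U:=\bigoplus_{u\in U}K[x_u]e_u$, where $x_ue_v=0$ for $u\ne v$, and let $N'_U\subset N_U$ consist of the elements $\sum_ug_ue_u$ with $\sum_ug_u(0)=0$. Define $M_U:=K\epsilon\oplus N'_U$, where $\epsilon$ has degree $0$, $x_u\epsilon=x_ue_u$ and $\iota_*\epsilon=\epsilon$. This $S$-module is generated by $\epsilon$ and $e_1-e_2$.

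Consider the $S_n$-linear map $M_n\to N_n$ extending the inclusion by $\epsilon\mapsto\sum_ue_u$. If $p\nmid n$, it is bijective, and $\reg M_n=0$. If $n$ is a positive multiple of $p$, its kernel and cokernel are both $K$, in degree $0$. Then $H^1_\fm(M_n)_0\ne0$ and $\reg M_n=1$.
\end{example}

Our proof uses noetherianity repeatedly, and does not say when the stable behavior begins.

\begin{problem}
For a symmetric chain in characteristic $0$, bound the least $n$ from which $\reg I_n$ is linear, in terms of given generators.
\end{problem}

\end{document}
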